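# The Kuramoto model is dynamically universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical all-to-all Kuramoto model reproduces any smooth flow on a closed manifold, to any accuracy, on an invariant manifold that attracts almost every orbit. Only the number of oscillators and their natural frequencies are chosen. Consequently there are open sets of frequencies for which almost every orbit is chaotic, with as many positive Lyapunov exponents as desired. We also prove that positive topological entropy occurs for every $N\ge5$ oscillators.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The Kuramoto model is

$$\dot\theta_j=\omega_j+\frac KN\sum_{k=1}^N\sin(\theta_k-\theta_j),\qquad \theta\in\mathbb T^N,\quad K>0. \tag{1}$$

It commutes with a common rotation of all phases. We call the induced flow on $\mathbb T^{N-1}$ the *reduced flow*. Multiplying $(\omega,K)$ by a positive constant only rescales time.

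### Previous results

Maistrenko, Popovych and Tass [11, 14] observed chaos in (1) numerically for $N\ge4$, with about half of the Lyapunov exponents positive. Smith and Gottwald [16] studied collective chaos for multimodal frequency distributions, using simulations and an approximate reduction.

Chiba [2] studied horseshoes in three-dimensional fast–slow systems with Bogdanov–Takens folds. He announced an application to chaotic invariant sets of (1) through a weak-coupling reduction, and left open whether his chaotic sets attract. Robust chaotic attractors have been proved to exist for phase oscillators with other coupling functions, by Karatetskaia, Kazakov, Safonov and Turaev [8].

I know of no published proof of chaos for (1) itself, attracting or not. The model is rigid: the coupling function and the graph are fixed, and the vector field is locally a gradient.

### New results

**Theorem 1 (universality).** Let $X$ be a smooth vector field on a closed connected manifold $M$. Let $r\ge2$ and $\eta>0$. For every sufficiently large $N$ there are $\Omega\in\mathbb Z^N$, $\zeta\in\mathbb R^N$ and $\kappa,K_0>0$ with the following property.

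If $0<K<K_0$ and $|\omega-\Omega-K^2\zeta|<K^3$, then the reduced flow has a normally attracting invariant $C^r$ submanifold diffeomorphic to $M\times\mathbb T$. This manifold attracts Lebesgue-almost every orbit, and on it

$$\dot s=1+O(K),\qquad \frac{dx}{ds}=\kappa K^2\big(X(x)+E(x,s)\big),\qquad \sup_s\|E(\cdot,s)\|_{C^r}\le\eta. \tag{2}$$

The circle factor cannot be dropped in general, because the reduced flow is a gradient flow on any simply connected invariant manifold.

**Corollary 2 (robust, observable chaos).** Fix any $K>0$.

(a) For every $k\ge1$ and all large $N$, there is a nonempty open set of $\omega$ for which almost every orbit has at least $k$ positive Lyapunov exponents. For these $\omega$ the reduced flow has an SRB measure of positive entropy.

(b) There is $N_1$ such that, for every $N\ge N_1$, there are at least $\lfloor N/N_1\rfloor$ positive Lyapunov exponents on a nonempty open set of frequencies and initial conditions.

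Here "$k$ positive exponents" means that the $k$-th singular value of the derivative of the flow grows at least exponentially. In particular, the open set in (a) contains no windows with a stable periodic orbit.

Universality also holds in the continuum limit. Suppose the frequency density is a finite mixture of Lorentzians with centres $\omega_a$, weights $m_a$ and width $\Delta$. The continuum model then has an invariant manifold governed by the Ott–Antonsen equations [13]

$$\dot z_a=(i\omega_a-\Delta)z_a+\tfrac K2\big(Z-\bar Zz_a^2\big),\qquad Z=\sum_a m_az_a,\quad |z_a|<1. \tag{3}$$

**Corollary 3.** Given $X,r,\eta$, there are such a mixture and a $K>0$ for which (3), modulo rotation, has a normally attracting invariant manifold $M\times\mathbb T$ carrying (2).

The number of oscillators in Theorem 1 is large and not explicit. A separate argument treats small systems.

**Theorem 4.** For every $N\ge5$ and $K>0$, the reduced flow has positive topological entropy for a nonempty open set of $\omega$.

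For $N\le3$ the entropy is zero [17], so only $N=4$ remains undecided. The frequency sets above are specially constructed, and nothing is claimed about typical frequencies. Nor do we decide whether the particular chaotic sets of [2] attract.

### The idea

At weak coupling, oscillators with equal frequencies synchronize into clusters. At second order, the phases of three clusters interact exactly when their frequencies form an arithmetic progression. The middle cluster acts as a mirror: it couples the outer two and feels no force itself. A set of integers is therefore a wiring diagram, whose connections are its three-term progressions. We construct a set with exactly the progressions needed to produce a given vector field.

Higher-order averaging was applied to (1) by Chiba and Pazó [3]. Resonant triples of populations appear in a generalized model of Komarov and Pikovsky [10]. Realizing arbitrary dynamics on an attracting manifold goes back to Smale [15].

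## 2. A reduction lemma

Fix $r\ge2$. *Normally attracting* means $r$-normally hyperbolic with no unstable normal direction. We use two groups of standard facts.

**(NH)** [6, 7]. Let $S$ be a closed normally hyperbolic invariant manifold of a smooth flow that acts on $S$ by isometries. Every diffeomorphism $C^r$-close to the time-one map has an $r$-normally hyperbolic invariant manifold $S'$ that is $C^r$-close to $S$. It is the maximal invariant set in a fixed neighbourhood of $S$. Forward orbits remaining in that neighbourhood lie on the stable manifold of $S'$, whose codimension is the number of unstable directions. On the stable manifold, asymptotic phase is a $C^{r-1}$ submersion onto $S'$.

**(CR)** [1, 4]. On a compact manifold, the chain recurrent set contains all $\omega$-limit sets and is upper semicontinuous under $C^0$ perturbation. It is the same for a flow and its time-one map, and the flow restricted to it is chain recurrent. It equals the zero set of the field if some function is strictly monotone along nonconstant orbits and takes finitely many values on the zeros.

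Call a smooth field $F$ on a closed manifold $P$ a *funnel onto $S$* if:

- its chain recurrent set equals its zero set;
- this set is a finite disjoint union of closed connected normally hyperbolic submanifolds;
- $S$ is the only one of them with no unstable direction.

Along $S$, let $\Pi$ be the projection onto $TS$ whose kernel is the image of $DF$.

A *periodic field* is a time-periodic vector field $V(p,t)$, jointly $C^r$, with a specified period. It is an *$\eta$-perturbation* of an autonomous field $F$ if its period is at most $\eta$ and $\sup_t\|V(\cdot,t)-F\|_{C^r}\le\eta$.

Let $V$ be a periodic field on $P$ and $W$ a periodic field on $S$ with $\kappa$ times its period. We say that $V$ *reduces to $W$ with factor $\kappa$* if there is a $C^r$ family of embeddings $\iota_t:S\to P$, with the period of $V$, such that:

1. $\iota_t(x(\kappa t))$ solves $V$ whenever $x$ solves $W$;
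2. $\iota_0(S)$ is normally attracting for the period map;
3. its basin has full measure, and asymptotic phase is a $C^1$ submersion on the basin.

Reductions compose, since the preimage of a null set under a submersion is null.

**Lemma 5.** Let $F$ be a funnel onto $S$, let $H$ be a smooth field on $P$, and let $\eta>0$. There is $\eta'>0$ such that, for $0<\delta\le\eta'$ and every $\eta'$-perturbation $H'$ of $H$, the field $F+\delta H'$ reduces with factor $\delta$ to an $\eta$-perturbation of $\Pi H|_S$.

*Proof.* Let $T$ be the multiple of the period closest to 1. As $\eta'\to0$, the solution map from time $t$ to $t+T$ tends in $C^r$ to the time-one map of $F$, uniformly in $t$. By (NH), $S$ continues to manifolds $S_t$. By uniqueness, these are periodic in $t$ and are carried to one another by the solutions.

By (CR), each forward orbit eventually stays near one component of the zero set of $F$. The orbits that do so for a component other than $S$ lie on stable manifolds of positive codimension. Thus the basin of $S_0$ has full measure.

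Let $\pi$ be the asymptotic phase map of $F$ near $S$. It is $C^{r+1}$, because $F$ is smooth and vanishes on $S$. Moreover $D\pi\,F=0$, and $D\pi=\Pi$ along $S$. Put $\iota_t=(\pi|_{S_t})^{-1}$. On $S_t$, the point $x=\pi(p)$ satisfies

$$\dot x=\delta\,D\pi\,H'(\iota_t(x),t).$$

As $\eta'\to0$, the maps $\iota_t$ tend in $C^r$ to the inclusion. The right side divided by $\delta$ therefore tends to $\Pi H$ in $C^r$. ∎

Write $F\succ_\eta Y$ if there are $\eta',\kappa>0$ such that every $\eta'$-perturbation of $F$ reduces with factor $\kappa$ to an $\eta$-perturbation of $Y$. The following properties are immediate.

- The relation is $C^r$-open in $F$, and survives multiplying $F$ by a positive constant.
- If $Y\succ_\eta X$, then for small $\eta'$ the relation $F\succ_{\eta'}Y$ implies $F\succ_\eta X$.
- In Lemma 5, $F+\delta H\succ_\eta\Pi H|_S$ for all small $\delta>0$.

## 3. The cluster equation

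Let $\mathcal A\subset\mathbb Z$ be finite, with $0,1\in\mathcal A$. A *progression* is a triple $(a,b,c)$ of distinct elements with $a+c=2b$, identified with its reverse. Given masses $m_a>0$ and a constant vector $\nu$, define the *cluster field* on $\mathbb T^{\mathcal A}$ by

$$C=\nu+\sum_{(a,b,c)}\frac{m_b}{a-c}\cos(\phi_a-2\phi_b+\phi_c)\,\big(m_c\partial_a-m_a\partial_c\big), \tag{4}$$

where $\partial_a=\partial/\partial\phi_a$. It is invariant under the free $\mathbb T^2$-action $\phi_a\mapsto\phi_a+t_0+at_1$. In statements about reduction, $C$ means the induced field on the quotient.

**Proposition 6.** Suppose $m_a=N_a/N$, where all $N_a$ are odd and $\sum N_a=N$. Let $\Omega_j=a$ for exactly $N_a$ indices $j$, and for those indices put

$$\zeta_j=\nu_a-\sigma_a,\qquad \sigma_a=\sum_{b\ne a}\frac{m_b(m_a+m_b)}{2(b-a)}.$$

Fix $\eta>0$, let $K$ be small, and let $|\omega-\Omega-K^2\zeta|<K^3$. Then the reduced flow has an angular coordinate $s$ with $\dot s=1+O(K)$. With $s$ as time, it reduces with factor $K^2$ to an $\eta$-perturbation of $C$.

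*Proof.* **Averaging.** Write (1) as $\dot\theta=\omega+Kf(\theta)$. Let $\langle\cdot\rangle$ be the average along $\theta+t\Omega$. Put

$$G=\langle f\rangle,\qquad u_j=-\frac1N\sum_{k:\,\Omega_k\ne\Omega_j}\frac{\cos(\theta_k-\theta_j)}{\Omega_k-\Omega_j}.$$

Then $Du\,\Omega=f-G$, and the substitution $\theta=\varphi+Ku(\varphi)$ gives

$$\dot\varphi=\Omega+KG+K^2(\zeta+Df\,u-Du\,G)+O(K^3).$$

Since $\langle Du\,G\rangle=0$, a second averaging step yields

$$\dot\varphi=\Omega+KG+K^2G_2+O(K^3),\qquad G_2=\zeta+\langle Df\,u\rangle. \tag{5}$$

The error is $O(K^3)$ in $C^r$. Both changes of variables commute with common rotation and with permutations inside a cluster $\{j:\Omega_j=a\}$.

**The second-order term.** Let $S$ be the torus on which $\varphi_j=\phi_{\Omega_j}$ for some $\phi\in\mathbb T^{\mathcal A}$. On $S$,

$$(Df\,u)_a=\sum_{b\ne a}m_b\cos(\phi_b-\phi_a)(u_b-u_a),\qquad u_b=-\sum_{c\ne b}\frac{m_c\cos(\phi_c-\phi_b)}{c-b}.$$

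The terms coming from $u_b$ survive averaging in two cases. For $c=a$ they give $m_am_b/(2(b-a))$. For $a+c=2b$ they give

$$\frac{m_bm_c}{a-c}\cos(\phi_a-2\phi_b+\phi_c).$$

The terms coming from $-u_a$ are

$$\frac{m_bm_c}{c-a}\cos(\phi_b-\phi_a)\cos(\phi_c-\phi_a).$$

For $c=b$ they average to $m_b^2/(2(b-a))$. For $b+c=2a$ they cancel in pairs under $b\leftrightarrow c$. The rest average to zero. The constants sum to $\sigma_a$, so $G_2|_S=C$.

**The first-order term is a funnel.** The field $G$ is the gradient of $\frac1{2N}\sum_a|Z_a|^2$, where $Z_a=\sum_{\Omega_j=a}e^{i\varphi_j}$. Consider the critical points for one cluster.

If $Z_a=0$, the unit vectors $e^{i\varphi_j}$ are not all collinear, because $N_a$ is odd. Hence $dZ_a$ has rank two, and $\{Z_a=0\}$ is a normally repelling manifold.

At any other critical point, $e^{i\varphi_j}=s_jZ_a/R$ with $s_j=\pm1$ and $R=\sum s_j>0$. The Hessian of $|Z_a|^2/2$ is

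$$x\mapsto\Big(\sum s_jx_j\Big)^2-R\sum s_jx_j^2.$$

Its kernel consists of the constant vectors. It is negative semidefinite if all $s_j=1$. If $s_j=-1$, it is positive on the $j$-th unit vector. By (CR), $G$ is a funnel onto $S$. The same holds on $\mathbb T^N/\mathbb T^2$, where $\mathbb T^2$ is generated by $(1,\dots,1)$ and $\Omega$.

**Reduction.** Let $s=\varphi_{j_1}-\varphi_{j_0}$, where $\Omega_{j_0}=0$ and $\Omega_{j_1}=1$. Let $\xi$ be the class of $\varphi$ in $\mathbb T^N/\mathbb T^2$. Then $(\xi,s)$ are coordinates for the reduced flow, and (5) becomes

$$\frac{d\xi}{d(Ks)}=G+K\big(G_2-ds(G)\,G+O(K)\big),$$

with period $2\pi K$. Apply Lemma 5 with $\delta=K$. Since $G$ vanishes on $S$ and $G_2$ is tangent to $S$, the limiting field is $C$. ∎

## 4. A universal class of trigonometric fields

Call a field $Y$ on $\mathbb T^n$ *admissible* if

$$Y_j(y)=\frac12+\sum_{\alpha:\,j(\alpha)=j}B_\alpha\cos\big(y_j+2\ell_\alpha\cdot y+\gamma_\alpha\big), \tag{6}$$

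where $\alpha$ ranges over a finite set, $B_\alpha>0$ and $\ell_\alpha\in\mathbb Z^n$.

**Proposition 7.** For every $X$ as in Theorem 1 and every $\eta>0$, there is an admissible $Y$ with $Y\succ_\eta X$.

*Proof.* Consider smooth fields $Y_j=\frac12+g_j$ with

$$g_j(y+\pi e_i)=(-1)^{\delta_{ij}}g_j(y). \tag{7}$$

All Fourier modes of $g_j$ lie in $e_j+2\mathbb Z^n$, so these fields are $C^r$ limits of admissible ones. By openness, it suffices to find $Y$ in this larger class. A field $g$ supported in a small ball about $0$ has a unique extension $g^\sharp$ satisfying (7) and supported in the translates of that ball by $\pi\mathbb Z^n$.

Embed $M$ in the open unit ball of $\mathbb R^n$, with codimension at least two. There is a smooth function $h_M$ on $\mathbb R^n$ such that:

- $h_M=|y|^2/2$ for $|y|\ge1$;
- $M$ is a nondegenerate manifold of minima;
- all other critical points are nondegenerate and have positive index.

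To construct it, use the squared distance to $M$ on a thin tube. Extend this to a Morse function on the connected cobordism between the tube and the unit sphere. Then cancel the critical points of index zero [12, Theorem 8.1].

Now put $Y^0_j=\frac12-\sin(y_j+\pi/6)$. Each coordinate has a sink at $0$ and a source at $2\pi/3$. Choose a smooth $h$, equal to $|y|^2/2$ near $0$, with $dh(Y^0)<0$ away from the zeros of $Y^0$. For small $\rho$, replace $h$ on $|y|\le\rho$ by $\rho^2h_M(y/\rho)$. Let $\chi$ be a cutoff equal to 1 on this ball and supported in $|y|<2\rho$. Define

$$F=Y^0+\big(\chi\,(-\nabla h-Y^0)\big)^\sharp.$$

On $|y|\le\rho$ we have $F=-\nabla h$. On $\rho\le|y|\le2\rho$, the field $F$ is a convex combination of two fields that strictly decrease $h$. On the other translates of the ball, $F-Y^0=O(\rho)$, while $dh(Y^0)$ is negative and bounded away from zero, because some coordinate is near $\pi$.

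So for small $\rho$, $h$ is a strict Lyapunov function and $F$ is a funnel onto $\rho M\cong M$. Extend $X$ to a field $\tilde X$ supported in $|y|<\rho$. By Lemma 5, $F+\delta\tilde X^\sharp\succ_\eta X$ for small $\delta$. ∎

## 5. Choosing the frequencies

Fix an admissible field (6). We first build a configuration in a lattice $\mathbb Z^D$, with origin $\mathbf o$, and then transfer it to $\mathbb Z$. *Reflection in $b$* is the map $z\mapsto2b-z$.

**Lemma 8 (wires).** Let $\mathcal P\subset\mathbb Z^D$ be finite, and let $\mathbf o$ and $z$ be distinct points of $\mathcal P$. Suppose

$$z=2\sum_{t=1}^d(b_t-c_t),\qquad b_t,c_t\in\mathcal P,\quad b_d\ne c_1.$$

Add $d$ new coordinates, with unit vectors $w_1,\dots,w_d$. Starting from $z_0=\mathbf o$, define $z_1,\dots,z_{4d}$ by reflecting successively in

$$w_1,b_1,\ \dots,\ w_d,b_d,\quad c_1,w_1,\ \dots,\ c_d,w_d.$$

Then $z_{4d}=z$. The points $w_1,\dots,w_d,z_1,\dots,z_{4d-1}$ are distinct and lie outside $\mathcal P$. Adjoining them to $\mathcal P$ creates exactly $4d$ progressions, those with ends $z_{i-1},z_i$.

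*Proof.* The successive pairs of reflections are translations by $2(b_t-w_t)$ and $2(w_t-c_t)$. Hence $z_{4d}=z$.

Call the projection to the new coordinates the *new part*, and put $w_I=\sum_{t\in I}w_t$. For $1\le t\le d$ the new parts are:

| point | $z_{2t-1}$ | $z_{2t}$ | $z_{2d+2t-1}$ | $z_{2d+2t}$ |
|---|---|---|---|---|
| new part | $2w_{[1,t]}$ | $-2w_{[1,t]}$ | $2w_{[t,d]}$ | $-2w_{[t+1,d]}$ |

The added points have nonzero new parts. These are distinct except for those of $z_{2d-1}$ and $z_{2d+1}$, and these two points differ by $2(b_d-c_1)\neq0$.

Consider a progression in the enlarged set. All new coordinates lie in $\{-2,0,1,2\}$. No end can be $w_t$, since no other point has odd $t$-th new coordinate. There are three possibilities for the middle.

*The middle is an added $z_i$.* One of its new coordinates has the extreme value $2$ or $-2$, so both ends share that value. All new coordinates of the three points then lie in $\{0,2\}$, or all in $\{0,-2\}$. Their new parts must therefore coincide. But no three points share a nonzero new part.

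*The middle lies in $\mathcal P$.* The ends have opposite new parts. By the table, they both lie in $\mathcal P$ or are consecutive points of the wire.

*The middle is $w_t$.* The ends have new parts $2w_I$ and $-2w_{I\setminus\{t\}}$, with $t\in I$. If $I=\{t\}$, then one end is $z_1$ and $t=1$, or one end is $z_{4d-1}$ and $t=d$. Otherwise $I\setminus\{t\}$ is $[1,t-1]$ or $[t+1,d]$, and one end is $z_{2t-2}$ or $z_{2d+2t}$. In each case, reflection in $w_t$ takes that end to a neighbour on the wire. ∎

### The lattice configuration

Start with independent unit vectors $e_1,\dots,e_n$ and $e'_\alpha$, one for each term of (6). Take the set consisting of $\mathbf o$, these unit vectors, and the points

$$a_j=4e_j\ \ (\textit{masters}),\qquad v_\alpha=4e'_\alpha\ \ (\textit{valves}),\qquad q_\alpha=8e'_\alpha-4e_{j(\alpha)}\ \ (\textit{signals}).$$

Its only progressions are the *outputs* $(a_{j(\alpha)},v_\alpha,q_\alpha)$. Indeed, the $e'_\alpha$-coordinate takes each of the values $1,4,8$ once and is otherwise zero. The only nonconstant progression in $\{0,1,4,8\}$ is $(0,4,8)$, which forces an output. The remaining points have coordinates in $\{0,1,4\}$, which contains no progression.

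Next write

$$v_\alpha=2(e'_\alpha+e'_\alpha),\qquad q_\alpha=2\Big(4e'_\alpha-2e_{j(\alpha)}+\sum_i\ell_{\alpha,i}(a_i-4e_i)\Big). \tag{8}$$

Expand each bracket into terms $\pm e'_\alpha,\pm e_i,\pm a_i$, without cancelling $a_i$ against $4e_i$. Write each term as a difference with $\mathbf o$, and put a term $e'_\alpha-\mathbf o$ first and last.

Apply Lemma 8 to each of these representations in turn, with fresh coordinates each time. The resulting set $\mathcal P\subset\mathbb Z^D$ contains all unit vectors. Its progressions are exactly the outputs and the steps of the wires.

### Transfer to the integers

For $L\ge3$ define the affine map

$$\Lambda(z)=1+\sum_{i=1}^Dz^{(i)}\,(2^{iL}-1),$$

where $z^{(i)}$ are the coordinates of $z$. For large $L$, it is injective on $\mathcal P$ and creates no new progressions, since a nonzero polynomial does not vanish at $2^L$ for large $L$. It sends $\mathbf o$ and the unit vectors to $1,2^L,\dots,2^{DL}$.

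Define the *ladder* and the frequency set by

$$\mathcal L=\{0,1,2,4,\dots,2^h\},\qquad \mathcal A=\Lambda(\mathcal P)\cup\mathcal L,$$

where $h=DL$ or $DL+1$. The two choices of $h$ give both parities of $|\mathcal A|$.

**Lemma 9.** Every progression in $\mathcal A$ lies in $\Lambda(\mathcal P)$ or is a ladder progression $(0,2^i,2^{i+1})$.

*Proof.* Work modulo the odd number $Q=2^L-1$. The elements of $\mathcal A$ congruent to 1 are exactly those of $\Lambda(\mathcal P)$. So if two members of a progression lie in $\Lambda(\mathcal P)$, all three do.

Suppose exactly one member $z$ does. If neither of the others is $0$, then

$$1+2^i\equiv2^{k+1}\quad\text{or}\quad 2^i+2^k\equiv2\pmod Q,\qquad 0<i,k<L.$$

Both are impossible by uniqueness of binary expansions. If $0$ is the middle, then $1+2^i\equiv0$, which is also impossible. If $0$ is an end, then $z$ is a power of two with exponent divisible by $L$ and at most $h+1$. Hence $z\in\mathcal L$.

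All remaining progressions therefore lie in $\mathcal L$. They have the stated form, because a sum of two distinct powers of two is not a power of two. ∎

From now on, identify the points of $\mathcal P$ with their images. Call $0,1,a_1,\dots,a_n$ the *roots*, and all other elements of $\mathcal A$ *followers*. Each follower is given as $a=2b-c$, with a *mirror* $b=b(a)$ and a *parent* $c=c(a)$:

- for $2^{i+1}$ in the ladder, the mirror is $2^i$ and the parent is $0$;
- for a point $z_i$ of a wire, $i\ge1$, the mirror is the centre of reflection and the parent is $z_{i-1}$.

Call this progression the *link* of $a$. Order the followers by listing the ladder, then the wires, postponing the valves to the end. We have established four properties.

1. Every progression is an output or the link of exactly one follower.
2. The mirror and parent of a follower are roots or earlier followers.
3. Valves and signals are never mirrors or parents.
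4. Following parents leads from any follower to $0$ or $1$. From a signal it leads to $1$.

## 6. Choosing the masses

**Proposition 10.** Let $Y$ be admissible and $\eta>0$. On either of the two sets $\mathcal A$ above there is a cluster field $C$, with positive masses summing to one, such that $C\succ_\eta Y$.

*Proof.* Multiplying the masses by $t$ and $\nu$ by $t^2$ multiplies $C$ by $t^2$, so we may ignore the normalization. Put

$$\psi_a=\phi_a-2\phi_{b(a)}+\phi_{c(a)},\qquad y_j=\phi_{a_j}-\phi_0-a_j(\phi_1-\phi_0).$$

By property 2, $(\phi_0,\phi_1,y,\psi)$ are coordinates on $\mathbb T^{\mathcal A}$, and $(y,\psi)$ are coordinates on the quotient by $\mathbb T^2$.

**Step 1: offsets.** For each follower we choose an angle $\beta_a$ in the open half-circle

$$(a-c(a))\sin\beta_a>0. \tag{9}$$

Let $S=\{\psi=\beta\}$, and consider the output phase $\Psi_\alpha=\phi_{a_j}-2\phi_{v_\alpha}+\phi_{q_\alpha}$, where $j=j(\alpha)$. It is $\mathbb T^2$-invariant, so we may evaluate it with $\phi_0=\phi_1=0$. Then all ladder phases are constant on $S$, and $\phi_{a_i}=y_i$. The phase at the end of a wire is $2\sum_t(\phi_{b_t}-\phi_{c_t})$ plus a constant. By (8),

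$$\Psi_\alpha|_S=y_j+2\ell_\alpha\cdot y+\gamma^0_\alpha+\beta_{q_\alpha}-2\beta_{v_\alpha}.$$

By property 3, $\gamma^0_\alpha$ does not depend on the offsets of valves or signals. Under (9), $\beta_{q_\alpha}-2\beta_{v_\alpha}$ ranges over an interval of length $3\pi$. We can therefore choose the offsets so that

$$\operatorname{sign}(a_j-q_\alpha)\cos\Psi_\alpha|_S=\cos(y_j+2\ell_\alpha\cdot y+\gamma_\alpha). \tag{10}$$

**Step 2: locking.** Let $\mu>0$ be small. Give $0$ and $1$ mass 1, and give the masters mass $\mu$. For now, give the valves mass zero. Define

$$F=\sum_{\text{followers }a}\frac{m_b}{a-c}(\cos\psi_a-\cos\beta_a)\,(m_c\partial_a-m_a\partial_c),\qquad b=b(a),\ c=c(a). \tag{11}$$

We claim that the other masses can be chosen in $(0,\mu]$ so that $F$ is a funnel onto $S$.

Number the followers in order. The first $k$ terms of (11) induce a field $F_k$ in the variables $\psi_1,\dots,\psi_k$. We show inductively that its chain recurrent set consists of the $2^k$ points $(\pm\beta_1,\dots,\pm\beta_k)$, that they are hyperbolic zeros, and that only $(\beta_1,\dots,\beta_k)$ is a sink.

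First give the $k$-th follower $a$ mass zero. Then $F_k$ is a skew product over $F_{k-1}$, with

$$\dot\psi_k=\frac{m_bm_c}{a-c}(\cos\psi_k-\cos\beta_k)+g(\psi_1,\dots,\psi_{k-1}).$$

Here $m_bm_c>0$ by property 3, and $g$ vanishes at every point $(\pm\beta_1,\dots,\pm\beta_{k-1})$. By (9), the circle over each such point has a hyperbolic sink at $\beta_k$ and a hyperbolic source at $-\beta_k$. The assertion for $F_k$ follows from (CR) and the triangular form of the Jacobian.

If $a$ is not a valve, now increase $m_a$ slightly. The listed points remain exact zeros, hyperbolic with the same indices. The chain recurrent set stays near them by (CR). It therefore equals them, since hyperbolic zeros are isolated invariant sets. This completes the induction.

The full field $F$ depends only on $\psi$ and vanishes whenever every $\psi_a=\pm\beta_a$. This proves the claim.

**Step 3: opening the valves.** Give $v_\alpha$ mass $\delta\lambda_\alpha$, where

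$$\lambda_\alpha=B_\alpha\,|a_{j(\alpha)}-q_\alpha|/m_{q_\alpha}.$$

Take (11) with these masses, add the output terms of (4), and add $\frac\delta2\sum_j\partial_{a_j}$. By property 1, the result is a cluster field $C$, with all constants absorbed into $\nu$. It has the form $C=F+\delta H$, with $H$ independent of $\delta$. On $S$,

$$H=\frac12\sum_j\partial_{a_j}+\sum_\alpha\frac{\lambda_\alpha\cos\Psi_\alpha}{a_{j(\alpha)}-q_\alpha}\big(m_{q_\alpha}\partial_{a_{j(\alpha)}}-\mu\,\partial_{q_\alpha}\big).$$

We compute $\Pi H$ on $\mathbb T^{\mathcal A}$, before taking the quotient. For $i=0,1$ let $I_i=\sum m_a\,d\phi_a$, summed over the root $i$ and its descendants under the parent relation, with the masses of Step 2.

The constant one-forms $I_0,I_1,d\phi_{a_1},\dots,d\phi_{a_n}$ annihilate every term of (11). They therefore annihilate the image of $DF$, and so take the same values on $H$ and $\Pi H$. By (10) and property 4,

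$$d\phi_{a_j}(\Pi H)=Y_j(y),\qquad I_0(\Pi H)=0,\qquad I_1(\Pi H)=-\mu\sum_j\big(Y_j(y)-\tfrac12\big).$$

On $TS$, each $d\phi_a$ is an integer combination of the root differentials, with coefficients independent of the masses. Hence $I_i=d\phi_i+O(\mu)$ on $TS$. Solving this constant-coefficient linear system gives $d\phi_0(\Pi H),\,d\phi_1(\Pi H)=O(\mu)$ in $C^r$. Therefore

$$dy(\Pi H)=Y+O(\mu)\quad\text{in }C^r,$$

uniformly over the masses chosen in Step 2.

Choose $\mu$ so that this error is below $\eta/2$. Then choose the masses as in Step 2, and finally choose $\delta$ by Lemma 5. ∎

**Proof of Theorem 1.** Propositions 7 and 10 give cluster fields $C\succ_\eta X$ for both parities of $|\mathcal A|$. Given a large $N$, take the one with $|\mathcal A|\equiv N\pmod2$. There are odd integers $N_a$ with sum $N$ and $N_a/N=m_a+O(1/N)$. By openness, $C\succ_\eta X$ still holds with masses $N_a/N$. Compose this reduction with the one in Proposition 6. ∎

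## 7. Proofs of the corollaries

**Proof of Corollary 2.** By scaling, it suffices to treat one value of $K$.

(a) Let $X$ be the suspension of a product of $k$ copies of a hyperbolic automorphism of $\mathbb T^2$. Its time-one map is partially hyperbolic, with a $k$-dimensional unstable bundle and an isometric one-dimensional centre.

Apply Theorem 1 with $\eta$ and $K$ small. By (2), a suitable iterate of the return map to $\{s=0\}$, restricted to $M$, is $C^1$-close to that time-one map. Partial hyperbolicity is $C^1$-open, and the normal directions are more strongly contracted. So $M$ is an attractor of this iterate, with a splitting

$$E^u\oplus E^c\oplus E^s,\qquad \dim E^u=k,\quad\dim E^c=1.$$

The invariant expanding cone field around $E^u$ extends to a trapping neighbourhood. Every orbit in the basin therefore has $k$ positive exponents, and the basin has full measure.

Cowieson and Young [5] proved that a partially hyperbolic attractor of a smooth diffeomorphism with one-dimensional centre carries an SRB measure. Its entropy is positive by Pesin's formula. Averaging it over the iterate and suspending gives the measure for the flow.

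(b) Fix a system from (a) with $k=1$ and $N_1$ oscillators, scaled so that the coefficient of each sine is 1. Split $N$ oscillators into $p=\lfloor N/N_1\rfloor$ copies of it and some singletons.

First leave these groups uncoupled. In each copy, the centre rates are close to zero compared with the unstable rates, and the copies are identical. The time-one map of the product therefore has a trapping region with a strictly invariant, expanding, $p$-dimensional cone field. This property is $C^1$-open.

Now take $K=N$ in (1), and add $2\pi iR$ to every frequency in the $i$-th group, with $R$ a large integer. In rotating coordinates, the terms coupling different groups oscillate rapidly with mean zero. By first-order averaging, the time-one map converges in $C^1$ to that of the product as $R\to\infty$. The trapping region and cone field persist. ∎

**Proof of Corollary 3.** Apply Theorem 1 with error $\eta/2$ and $\omega=\Omega+K^2\zeta$. The torus of synchronized clusters is then exactly invariant. By uniqueness in (NH), it contains the manifold $M\times\mathbb T$.

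Use the cluster frequencies and masses in (3). For $\Delta=0$, the torus $|z_a|=1$ carries exactly this cluster dynamics. The quantities $\rho_a=1-|z_a|^2$ satisfy

$$\dot\rho_a=2\Delta|z_a|^2-K\operatorname{Re}(Z\bar z_a)\,\rho_a. \tag{12}$$

On the torus, the mean of $\operatorname{Re}(Z\bar z_a)$ over any time interval of length $2\pi$ is $m_a+O(K)$. The new directions thus contract at rates of order $K$, whereas the rates along $M\times\mathbb T$ are $O(K^2)$.

The manifold is therefore normally attracting for (3), and persists in $C^r$ for small $\Delta>0$ [7]. Variation of constants in (12) shows that $\rho_a>0$ on the continued manifold. ∎

## 8. Five oscillators suffice

We prove Theorem 4. Number the oscillators from $0$, put $\epsilon=K/N$, and take

$$\Omega=(0,1,2,3,9,10^2,10^3,\dots)\in\mathbb Z^N,\qquad \omega=\Omega+\epsilon^2\zeta+\epsilon^3\zeta'+O(\epsilon^4).$$

By scaling, it suffices to prove positive entropy for small $\epsilon$. The arbitrary $O(\epsilon^4)$ term provides the open set. The full flow is an isometric extension of the reduced flow, so the two have the same entropy.

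### Normal form

Define $f$ and $u$ as in Section 3, but without the factor $1/N$. Write $[u,f]=Df\,u-Du\,f$. Now $\langle f\rangle=0$ and $[u,\Omega]=-f$. Pulling back by the time-$\epsilon$ map of $u$ and removing the oscillating terms gives

$$\dot\phi=\Omega+\epsilon^2\big(\zeta+\tfrac12\langle[u,f]\rangle\big)+\epsilon^3\big(\zeta'+\tfrac13\langle[u,[u,f]]\rangle\big)+O(\epsilon^4).$$

Integration by parts gives $\frac12\langle[u,f]\rangle=\langle Df\,u\rangle$. So the second-order term is (4) with unit masses, and its progressions are $(0,1,2)$ and $(1,2,3)$. Put

$$p=\phi_0-2\phi_1+\phi_2,\qquad q=\phi_1-2\phi_2+\phi_3,\qquad \chi=2\phi_0-3\phi_3+\phi_4.$$

A Fourier mode at third order is orthogonal to $\Omega$, has coefficient sum zero, and has positive coefficients summing to at most 3. It cannot involve $\phi_j$ for $j\ge5$. If it involves $\phi_4$, it is $\pm\chi$. Otherwise it is an integer combination of $p$ and $q$.

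The mode $e^{i\chi}$ arises only from the following terms of $f$, whose frequencies are $-3$ and $6$:

$$U=\tfrac1{2i}e^{i(\phi_0-\phi_3)}(\partial_3-\partial_0),\qquad W=\tfrac1{2i}e^{i(\phi_4-\phi_3)}(\partial_3-\partial_4).$$

The corresponding terms of $u$ are $U/(-3i)$ and $W/(6i)$. Their contribution to $\frac13[u,[u,f]]$ is

$$-\tfrac1{18}[U,[U,W]]=\tfrac i{144}e^{i\chi}(2\partial_0+\partial_3-3\partial_4).$$

In the time $\tau=\epsilon^2t$, and for suitable $\zeta,\zeta'$, we obtain

$$\begin{aligned}(p,q)'&=(\cos q,-\cos p)+\epsilon\big[b+g(p,q)-\tfrac1{72}(2,1)\sin\chi\big]+O(\epsilon^2),\\ \chi'&=\mu-\cos p-\tfrac32\cos q+O(\epsilon).\end{aligned} \tag{13}$$

Here $g$ is a trigonometric polynomial, and $\mu\in\mathbb R$ and $b\in\mathbb R^2$ can be chosen freely.

### Splitting of separatrices

At $\epsilon=0$, the planar system conserves $h=\sin p+\sin q$. Its saddles $\pm(\pi/2,-\pi/2)$ lie in $\{h=0\}$ and are joined in a cycle by two orbits:

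$$\Gamma_+\subset\{q=-p\},\qquad \Gamma_-\subset\{q=p-\pi\},\qquad \pm\cos p=\cos q=\operatorname{sech}\tau\ \text{ on }\Gamma_\pm.$$

Let $\Sigma_\pm$ be a short transversal to $\Gamma_\pm$ at $\tau=0$, multiplied by the torus of remaining angles.

Apply (NH) to the time-$T$ map, with $T\in2\pi\mathbb Z$ nearest to $\epsilon^{-2}$. The saddles continue to normally hyperbolic tori of codimension two. Their stable and unstable manifolds meet $\Sigma_\pm$ in graphs $h=h^s$ and $h=h^u$ over the remaining angles.

The tori move by $O(\epsilon)$, so $h=O(\epsilon^2)$ on them. Integrating $h'$ from (13) along the stable and unstable manifolds gives Melnikov's formula, uniformly in the remaining angles:

$$h^u-h^s=\epsilon\Big[\pi(b_2\pm b_1)+g_\pm-\frac{1\pm2}{72}\operatorname{Im}\big(e^{i\chi}J_\pm(\mu)\big)+o(1)\Big].$$

Here $g_\pm$ are constants, and

$$J_\pm(\mu)=\int_{\mathbb R}\exp\Big(i\mu\tau-i\big(\tfrac32\pm1\big)\int_0^\tau\operatorname{sech}\Big)\operatorname{sech}\tau\,d\tau.$$

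Each $J_\pm$ is the Fourier transform of a nonzero, exponentially decaying function. It is thus real analytic and not identically zero. Fix $\mu>3$ with $J_+(\mu)J_-(\mu)\ne0$, and choose $b$ to cancel both constant terms. Then

$$h^u-h^s=\epsilon\big(A_\pm\sin(\chi-\chi_\pm)+o(1)\big)\ \text{ on }\Sigma_\pm,\qquad A_\pm\ne0. \tag{14}$$

### A topological horseshoe

The following path-crossing argument is in the spirit of Kennedy and Yorke [9]. Fix a small $\epsilon$.

Let $R_\pm\subset\Sigma_\pm$ be the set where $|\chi-\chi_\pm|\le1$ and $h$ is within $\sigma$ of $h^s$, on the side from which orbits continue along $\Gamma_\mp$. A path *crosses* $R_\pm$ if it lies in $R_\pm$ and joins the face $h=h^s$ to the opposite face.

The flow defines a continuous flight map from $R_\pm\setminus\{h=h^s\}$ to $\Sigma_\mp$. Its image approaches $\{h=h^u\}$ uniformly as $\sigma\to0$. By (14), we can fix $\sigma$ so small that, on this image, $h-h^s$ has modulus greater than $\sigma$ and opposite signs at $\chi=\chi_\mp-1$ and $\chi=\chi_\mp+1$.

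Let $\Theta$ be the increase of the lifted angle $\chi$ during a flight. Since $\mu>3$, it is comparable to the flight time. It tends to infinity at the face $h=h^s$, and is at most some $\Theta_0$ on the opposite face. Choose disjoint closed intervals $I_1,I_2\subset(\Theta_0,\infty)$ of length 11. The sets

$$R^i_\pm=\{\Theta\in I_i\}\subset R_\pm,\qquad i=1,2,$$

are compact and disjoint.

Every path crossing $R_\pm$ contains, for each $i$, a subpath in $R^i_\pm$ on which $\Theta$ runs from one end of $I_i$ to the other. The initial value of $\chi$ varies by at most 2. The arrival value therefore varies by at least $9>2\pi+2$, and passes through a whole lift of $[\chi_\mp-1,\chi_\mp+1]$. By the choice of $\sigma$, the image of a further subpath crosses $R_\mp$.

By induction and compactness, every sequence in $\{1,2\}^{\mathbb N}$ is the itinerary of an orbit. The flight map thus has a compact forward-invariant set that factors onto the full two-shift. Flight times on this set are bounded, so the flow has positive topological entropy. ∎
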